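\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}

\begin{document}

\title[Invariance of strict pseudoconvexity]{An estimate for biholomorphic maps and the invariance of strict pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the squeezing function to show that a biholomorphism between bounded $\mathcal C^2$ domains, one of which is strictly pseudoconvex, extends to a $\mathcal C^{3/2}$ diffeomorphism of the closures. The exponent is sharp. It follows that strict pseudoconvexity is a biholomorphic invariant of bounded $\mathcal C^2$ domains, which answers questions of Forn\ae ss--Wold and Zimmer.
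\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\mathbb C^n$, $n\geq2$, be a bounded domain, and let $z\in D$. The squeezing function $S_D(z)$ is the supremum of the radii $r$ for which some injective holomorphic map $\Psi:D\to\mathbb B^n$ satisfies $\Psi(z)=0$ and $r\mathbb B^n\subset\Psi(D)$. If $D$ is strictly pseudoconvex of class $\mathcal C^2$, then
\begin{equation}\label{squeeze}
\lim_{z\to bD}S_D(z)=1
\end{equation}
by \cite{DFW,DGZ}. One exposes a boundary point and applies automorphisms of the ball, so that the domain is caught between two almost equal balls. Forn\ae ss and Wold \cite{FW1} made this quantitative and used it to estimate invariant metrics. We apply the same idea to the boundary regularity of biholomorphic maps.

By Fefferman's theorem \cite{Fe}, a biholomorphism between $\mathcal C^\infty$ strictly pseudoconvex domains is smooth up to the boundary. For $\mathcal C^m$ boundaries with $m>2$ it is still a diffeomorphism of the closures \cite{PK}, and the precise loss is half a derivative \cite{Kh}. The class $\mathcal C^2$, in which strict pseudoconvexity is defined, is not covered by these results. Here the classical H\"older exponent $1/2$ (see \cite{He}) was improved by Sukhov \cite{Su} to any exponent below $1$, and as far as we know even Lipschitz regularity has remained open. We obtain the sharp exponent $3/2$, and we need only one of the two domains to be strictly pseudoconvex. Let $\delta_\Omega$ denote the distance to $b\Omega$.

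\begin{theorem}\label{regularity}
Let $D\subset\mathbb C^n$ be a bounded strictly pseudoconvex domain of class $\mathcal C^2$, let $\Omega\subset\mathbb C^n$ be a bounded domain of class $\mathcal C^1$, and let $f:\Omega\to D$ be biholomorphic.
\begin{itemize}
\item[(i)] The map $f$ extends to a homeomorphism $\overline\Omega\to\overline D$, and both $f$ and $f^{-1}$ are H\"older continuous.
\item[(ii)] If $\Omega$ is of class $\mathcal C^{1,\alpha}$, $0<\alpha\leq1$, then
$$
|\nabla^3f|\leq C\,\delta_\Omega^{\alpha-5/2}.
$$
Hence $f\in\mathcal C^{\alpha+1/2}(\overline\Omega)$ when $\alpha\neq1/2$.
\item[(iii)] If moreover $\alpha>1/2$, then $\det f'$ has no zeros on $\overline\Omega$, and $f^{-1}\in\mathcal C^{\alpha+1/2}(\overline D)$.
\end{itemize}
In particular, if $\Omega$ is of class $\mathcal C^2$, then $f:\overline\Omega\to\overline D$ is a $\mathcal C^{3/2}$ diffeomorphism.
\end{theorem}

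Forn\ae ss and Wold asked whether a bounded $\mathcal C^2$ domain which is biholomorphic to the ball must be strictly pseudoconvex \cite[Problem 4.5]{FW2}. Zimmer asked the same with any $\mathcal C^2$ strictly pseudoconvex domain in place of the ball \cite[Question 3]{Z1}. The answer was known to be yes when both domains are of class $\mathcal C^\infty$ \cite{Be}, and when the domain in question is convex of class $\mathcal C^{2,\alpha}$ \cite{Z1}. The related question of whether \eqref{squeeze} forces strict pseudoconvexity is studied in \cite{JK,Z1} and, most recently, in \cite{Q}. For $\mathcal C^2$ domains it does not, even if they are convex \cite{FW2}. Nevertheless, Theorem \ref{regularity} answers both questions.

\begin{theorem}\label{invariance}
Let $\Omega$ and $D$ be biholomorphic bounded domains of class $\mathcal C^2$ in $\mathbb C^n$. If $D$ is strictly pseudoconvex, then so is $\Omega$.
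\end{theorem}

Section \ref{example} shows that the exponents in (ii) and (iii), and the threshold $\alpha>1/2$, are sharp. The exponent $3/2$ is sharp already for strictly convex $\mathcal C^2$ domains.

The advantage of the squeezing maps is that, after composition with $f$, they rescale $\Omega$ although we know nothing about its Levi form. In the limit, Euclidean translations of $\Omega$ become a flow on the ball, which we can identify. Obtaining automorphisms from translations by scaling is an idea found in \cite{BP,Z2}. We also borrow Pinchuk's dilations \cite{Pi}, and the use of Gromov hyperbolicity for boundary extension from \cite{BB}.

\section{Proof of Theorem \ref{invariance}}

We write $K$ for the Kobayashi metric and $d$ for the Kobayashi distance. For $q\in b\Omega$ we let $\nu_q$ be the inner unit normal, and we set $q(t)=q+t\nu_q$.

Let $D$ be as in Theorem \ref{regularity}. By \cite[Proposition 1.2]{BB} we have
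\begin{equation}\label{metric}
K_D(z,\xi)^2=(1+o(1))\left(\frac{|\xi_N|^2}{4\delta_D(z)^2}+\frac{L(\xi_T)}{\delta_D(z)}\right)
\end{equation}
uniformly as $z\to bD$. Here $\xi_N$ and $\xi_T$ are the complex normal and tangential parts of $\xi$ at the nearest boundary point, and $L$ is the Levi form there of a defining function with unit gradient. In particular
\begin{equation}\label{half}
K_D(z,\xi)\geq c\,|\xi|\,\delta_D(z)^{-1/2}.
\end{equation}
The following converse is well known.

\begin{lemma}\label{converse}
Let $\Omega$ be a bounded $\mathcal C^2$ domain with $K_\Omega(w,\xi)\geq c|\xi|\delta_\Omega(w)^{-1/2}$ for some $c>0$. Then $\Omega$ is strictly pseudoconvex.
\end{lemma}

\begin{proof}
Suppose that the Levi form at $q$ is $\leq0$ on a unit complex tangent vector $\xi$. Let $r$ be a defining function with $|\nabla r(q)|=1$. For a suitable $b\in\mathbb C$ the disc $\varphi(\lambda)=q+\lambda\xi+b\lambda^2\nu_q$ satisfies $r\circ\varphi\leq o(|\lambda|^2)$. So
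$$
r(\varphi(\lambda)+t\nu_q)\leq-t/2+o(|\lambda|^2).
$$
For any fixed $M$ and all small $t$, this is negative when $|\lambda|\leq M\sqrt t$. Hence $\sqrt t\,K_\Omega(q(t),\xi)\to0$, a contradiction.
\end{proof}

\emph{Proof of Theorem \ref{invariance}:}
Let $f:\Omega\to D$ be biholomorphic. Theorem \ref{regularity} with $\alpha=1$ gives $|f'(w)\xi|\geq c|\xi|$ and $\delta_D\circ f\leq C\delta_\Omega$. So \eqref{half} carries over to $\Omega$, and Lemma \ref{converse} applies.
$\hfill\square$

\section{Proof of Theorem \ref{regularity}}

Fix a $\mathcal C^2$ defining function $\rho$ for $D$ which is strictly plurisubharmonic near $bD$. We will use the unbounded model of the ball,
$$
\mathbb S=\{x\in\mathbb C^n:\eta(x)>0\},\qquad \eta(x)=\re x_1-|x'|^2,
$$
with base point $\mathbf e=(1,0,\dots,0)$. The right half plane is denoted by $\mathbb H$. Convergence of maps is always locally uniform. We begin by putting \eqref{squeeze} in the form that we need.

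\begin{lemma}\label{setup}
Let $z_j\in D$ tend to $bD$. After passing to a subsequence, there are injective holomorphic maps $\Lambda_j:D\to\mathbb S$ with $\Lambda_j(z_j)=\mathbf e$ such that
\begin{itemize}
\item[(i)] each compact subset of $\mathbb S$ lies in $\Lambda_j(D)$ for large $j$,
\item[(ii)] $\rho\circ\Lambda_j^{-1}/\rho(z_j)\to\eta$ on $\mathbb S$,
\item[(iii)] $\det(\Lambda_j^{-1})'/\det(\Lambda_j^{-1})'(\mathbf e)\to1$ on $\mathbb S$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{squeeze} and the Cayley transform there are injective holomorphic maps $\Psi_j:D\to\mathbb S$ with $\Psi_j(z_j)=\mathbf e$ which satisfy (i). By monotonicity, the Kobayashi metrics and distances of $\Psi_j(D)$ converge to those of $\mathbb S$.

Let $p_j\in bD$ be nearest to $z_j$. Choose unitary coordinates centered at $p_j$ in which $z_j=(\epsilon_j,0)$, $\epsilon_j>0$. Then, uniformly in $j$,
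$$
\rho(z)/|\nabla\rho(p_j)|=-\re z_1+\re Q_j(z')+L_j(z')+O(|z_1||z|)+o(|z|^2),
$$
where $Q_j$ is a holomorphic quadratic form and $L_j$ is the Levi form. Choose linear maps $A_j$ with $L_j(A_jx')=|x'|^2$, and set
$$
P_j(x)=\big(\epsilon_jx_1+\epsilon_jQ_j(A_jx'),\ \sqrt{\epsilon_j}\,A_jx'\big).
$$
This is an automorphism of $\mathbb C^n$ with constant Jacobian. It satisfies $P_j(\mathbf e)=z_j$ and $\rho\circ P_j/\rho(z_j)\to\eta$.

A subsequence of $\Psi_j\circ P_j$ converges to a self-map $\Theta$ of $\mathbb S$ fixing $\mathbf e$. Since $K_{\mathbb S}(\mathbf e,\xi)^2=|\xi_1|^2/4+|\xi'|^2$, formula \eqref{metric} shows that $\Theta'(\mathbf e)$ is an isometry. By Cartan's theorem $\Theta$ is an automorphism. Set $\Lambda_j=\Theta^{-1}\circ\Psi_j$. Then $\Lambda_j\circ P_j\to\mathrm{id}$, so also $P_j^{-1}\circ\Lambda_j^{-1}\to\mathrm{id}$ on $\mathbb S$. This gives (ii) and (iii).
\end{proof}

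We may assume that $\diam\Omega\leq1$. We write
$$
\delta=\delta_\Omega,\qquad u=-\rho\circ f,\qquad J=\det f'.
$$
The constants $C,c>0$ below never depend on the boundary point or on the scale, and $a\asymp b$ means $c\leq a/b\leq C$. Let $v(w)$ be the Euclidean volume of $\{\xi:K_\Omega(w,\xi)<1\}$. From \eqref{metric}, \eqref{half} and $K_\Omega(w,\xi)\leq|\xi|/\delta(w)$ we get
\begin{equation}\label{basic}
\Big|\log\frac{u(w)}{u(w')}\Big|\leq Cd_\Omega(w,w'),\qquad v\asymp\frac{u^{n+1}}{|J|^2},\qquad |f'|\leq C\frac{u^{1/2}}{\delta}.
\end{equation}

Each $w\in\Omega$ equals $q(\delta(w))$, where $q$ is a nearest boundary point. Since $b\Omega$ is of class $\mathcal C^1$, for each $\vartheta\in[0,\pi/2)$ there is $r_\vartheta>0$ such that
\begin{equation}\label{cone}
w+\sigma\nu_q\in\Omega\quad\text{and}\quad\delta(w+\sigma\nu_q)\geq\tfrac12\re\sigma
\end{equation}
whenever $q\in b\Omega$, $w\in\overline\Omega$, $|w-q|\leq r_\vartheta$, $0<|\sigma|\leq r_\vartheta$ and $|\arg\sigma|\leq\vartheta$. We fix a small $t_0>0$. For $t,t'\leq t_0$ we have $t/2\leq\delta(q(t))\leq t$, and so
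\begin{equation}\label{upper}
d_\Omega(q(t),q(t'))\leq2|\log(t/t')|.
\end{equation}

Let $q_j\in b\Omega$ and $t_j\to0$. Set $\nu_j=\nu_{q_j}$ and $w_j=q_j(t_j)$. Pass to a subsequence for which $q_j$ converges, $\nu_j\to\nu$, and Lemma \ref{setup} holds with $z_j=f(w_j)$. We set
$$
g_j=\Lambda_j\circ f:\Omega\to\mathbb S,\qquad E_j=g_j^{-1},\qquad T_j^\sigma(x)=g_j\big(E_j(x)+\sigma t_j\nu_j\big),
$$
and we call this a \emph{rescaling} at $w_j$. The maps $E_j$ are uniformly bounded. So for fixed $s>0$, \eqref{cone} shows that $T_j^s$ is defined on a fixed neighborhood of $\mathbf e$ for large $j$. By \eqref{upper} the points $T_j^s(\mathbf e)$ stay in a compact subset of $\mathbb S$. Let $\operatorname{Jac}$ denote the Jacobian with respect to the invariant volume of $\mathbb S$. Translations preserve Euclidean volume, and $K_{g_j(\Omega)}\to K_{\mathbb S}$. Hence
\begin{equation}\label{jac}
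\operatorname{Jac}T_j^s(\mathbf e)=(1+o(1))\,\frac{v(q_j(t_j))}{v(q_j((1+s)t_j))}.
\end{equation}

The proof consists of four estimates, of which only the last requires more than $\mathcal C^1$ regularity of $b\Omega$:
\begin{itemize}
\item[(a)] the growth of $v$ along the normals,
\item[(b)] the Euclidean size of Kobayashi balls in $\Omega$,
\item[(c)] the first derivatives of $f$, and
\item[(d)] the third derivatives of $f$.
\end{itemize}

\subsection{Estimate (a)}

\begin{lemma}\label{doubling}
We have $v(q(2t))\leq Cv(q(t))$ for all $q\in b\Omega$ and all small $t$.
\end{lemma}

\begin{proof}
By \eqref{basic} and \eqref{upper} it is enough to bound
$$
m(q,t)=\log|J(q(t))/J(q(2t))|
$$
from above. We claim that there are $M$ and $t_1>0$ such that $m(q,2t)\geq m(q,t)$ whenever $t\leq t_1$ and $m(q,t)\geq M$. The bound follows by iterating the claim, since $m$ is bounded for $t_1\leq t\leq2t_1$.

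If the claim fails, there are $q_j$ and $t_j\to0$ with $m_j=m(q_j,t_j)\to\infty$ and $m(q_j,2t_j)<m_j$. The functions
$$
h_j(\zeta)=\frac1{m_j}\log\left|\frac{J(q_j+\zeta t_j\nu_j)}{J(q_j+t_j\nu_j)}\right|
$$
are harmonic near any given compact subset of $\mathbb H$ for large $j$. They satisfy
$$
h_j(1)=0,\qquad h_j(2)=-1,\qquad h_j(4)>-2.
$$

Let $\sigma$ be as in \eqref{cone}, and let $\varphi$ be a holomorphic disc in $\Omega$ whose center $w$ satisfies $|w-q|\leq r_\vartheta/2$. By the Schwarz lemma and \eqref{cone}, $\lambda\mapsto\varphi(r_\vartheta\lambda/2)+\sigma\nu_q$ is again a disc in $\Omega$. Hence $v(w+\sigma\nu_q)\geq(r_\vartheta/2)^{2n}v(w)$. Together with \eqref{basic} this gives
\begin{equation}\label{mono}
h_j(\zeta+\sigma)\leq h_j(\zeta)+O(1/m_j)
\end{equation}
locally uniformly for $(\zeta,\sigma)\in\mathbb H\times\mathbb H$.

So we may apply Harnack's inequality to $1+h_j(\zeta)-h_j(\zeta+1)$, which equals $2$ at $\zeta=1$. It shows that $h_j(\zeta)-h_j(\zeta+1)$ is locally uniformly bounded. For an integer $N>\re\zeta+1$, \eqref{mono} gives
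$$
h_j(N)-o(1)\leq h_j(\zeta+1)\leq h_j(1)+o(1).
$$
Thus the $h_j$ are locally uniformly bounded. A subsequence converges to a harmonic function $h$ on $\mathbb H$ with $h(\zeta+\sigma)\leq h(\zeta)$ whenever $\re\sigma\geq0$. Then $h$ does not depend on $\im\zeta$, and so $h=1-\re\zeta$. This contradicts $h(4)\geq-2$.
\end{proof}

\subsection{Estimate (b)}

\begin{lemma}\label{harnack}
For $w,w'\in\Omega$ we have $|\log(\delta(w)/\delta(w'))|\leq C(d_\Omega(w,w')+1)$.
\end{lemma}

\begin{proof}
Since $d_\Omega$ is a length metric, it is enough to find $c>0$ such that $d_\Omega(a,b)\leq c$ implies $\delta(b)\geq c\delta(a)$. Suppose instead that $d_\Omega(a_j,b_j)\to0$ and $\delta(b_j)/\delta(a_j)\to0$. Then $\delta(a_j)\to0$. Write $a_j=q_j(2t_j)$ with $2t_j=\delta(a_j)$, and rescale at $q_j(t_j)$.

Choose a neighborhood $V$ of $\mathbf e$ on which $|E_j-q_j|\leq r_0$ for large $j$. A subsequence of $T_j^1$ converges to a map $T:V\to\mathbb S$. By \eqref{jac} and Lemma \ref{doubling}, $T'(\mathbf e)$ is invertible. So for large $j$ the set $T_j^1(V)$ contains a fixed neighborhood of
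$$
T(\mathbf e)=\lim g_j(a_j)=\lim g_j(b_j).
$$
This means that $b_j\in E_j(V)+t_j\nu_j$. Then $\delta(b_j)\geq t_j/2$ by \eqref{cone}, a contradiction.
\end{proof}

Let $B(w,R)$ denote the closed ball for $d_\Omega$. Diameters are always Euclidean.

\begin{lemma}\label{shrink}
There are $R,\beta_0>0$ such that $\diam B(w,R)\leq C\delta(w)^{\beta_0}$ for all $w\in\Omega$.
\end{lemma}

\begin{proof}
The space $(D,d_D)$ is proper and geodesic, and it is Gromov hyperbolic by \cite[Theorem 1.4]{BB}. Hence the same holds for $(\Omega,d_\Omega)$. By \eqref{upper} and Lemma \ref{harnack}, the normal segments $s\mapsto q(e^{-s})$, $e^{-s}\leq t_0$, are quasi-geodesics with uniform constants. By the stability of quasi-geodesics \cite[III.H.1.7]{BH} there is $R>0$ with the following property. In a quadrilateral whose sides are geodesics or normal segments, each side lies within distance $R$ of the union of the other three.

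Let $t$ be small and $w'\in B(q(t),R+1)$. Write $w'=q'(t')$ with $t'=\delta(w')\leq Ct$. Consider the quadrilateral with vertices $q(t),q(t_0),q'(t_0),q'(t')$, formed by two normal segments and two geodesics. Fix $\lambda>1$ so large that always $d_\Omega(q(t),q(\lambda t))>2R+1$. The geodesic from $q(t_0)$ to $q'(t_0)$ lies in a fixed compact set. So for small $t$ the point $q(\lambda t)$ has distance more than $R$ from both geodesic sides. Hence some point $q'(t'')$, $t''\leq t_0$, lies in $B(q(\lambda t),R)$. Lemma \ref{harnack} gives $t''\leq Ct$, so $|w'-q'(t'')|\leq Ct$. We have shown that
\begin{equation}\label{diam1}
\diam B(q(t),R+1)\leq\diam B(q(\lambda t),R)+Ct.
\end{equation}

Next, there is $\kappa<1$ such that for all $w$ near $b\Omega$,
\begin{equation}\label{diam2}
\diam B(w,R)\leq\kappa\diam B(w,R+1).
\end{equation}
Otherwise we rescale at points $w_j\to b\Omega$ at which the quotient of the two diameters tends to $1$. A subsequence of $(E_j-w_j)/\diam B(w_j,R+1)$ converges on $\{d_{\mathbb S}(\mathbf e,\cdot)<R+1\}$ to a holomorphic map $\Phi$. We have $|\Phi(x)-\Phi(y)|\leq1$, with equality for some $x,y$ within distance $R$ of $\mathbf e$. By the maximum principle equality holds for all $x,y$, which is absurd for $x=y$.

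By \eqref{diam1} and \eqref{diam2}, the bounded function $m(t)=\sup_q\diam B(q(t),R)$ satisfies $m(t)\leq\kappa m(\lambda t)+Ct$ for small $t$. Choose $\beta_0\in(0,1)$ with $\kappa\lambda^{\beta_0}<1$. Iteration gives $m(t)\leq Ct^{\beta_0}$.
\end{proof}

\subsection{Estimate (c)}

\begin{lemma}\label{flow}
Every rescaling has a subsequence for which there is an automorphism $\Theta$ of $\mathbb S$, fixing $\mathbf e$, such that
\begin{align*}
T_j^\sigma(x)&\to\Theta\big(\Theta^{-1}(x)+(\sigma,0)\big)&&\text{for }(\sigma,x)\in\mathbb H\times\mathbb S,\\
g_j(q_j+t_jy)&\to\Theta(\langle y,\nu\rangle,0)&&\text{for }y\in\mathbb C^n,\ \re\langle y,\nu\rangle>0.
\end{align*}
\end{lemma}

\begin{proof}
By Lemma \ref{shrink} every limit of the maps $E_j$ is constant near $\mathbf e$. Hence $E_j-q_j\to0$ on all of $\mathbb S$. By \eqref{cone}, $T_j^\sigma(x)$ is then defined on any compact subset of $\mathbb H\times\mathbb S$ for large $j$. A subsequence converges to a holomorphic map $(\sigma,x)\mapsto T^\sigma(x)\in\mathbb S$. By \eqref{jac} and Lemma \ref{doubling},
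\begin{equation}\label{poly}
\operatorname{Jac}T^{2^k-1}(\mathbf e)\geq C^{-k},\qquad k=1,2,\dots
\end{equation}
In particular $\det(T^1)'$ has no zeros, by Hurwitz's theorem.

We first show that $T^\sigma$ is the flow of a projective vector field. Let $X_j=(E_j')^{-1}t_j\nu_j$. The chain rule gives $\partial_\sigma T_j^\sigma=(T_j^\sigma)'X_j$. Taking $\sigma=1$, we see that $X_j$ converges to a holomorphic vector field $X$ on $\mathbb S$. The local complex flow of $X_j$ is $T_j^\sigma$. So $T^\sigma$ agrees near $\mathbf e$ with the local flow of $X$ for small $\sigma\in\mathbb H$. For small real $s$, Vitali's theorem now shows that $T^{\epsilon+is}$ converges, as $\epsilon\searrow0$, to a self-map of $\mathbb S$ which agrees near $\mathbf e$ with the time $s$ map of $iX$. By the identity theorem these self-maps form a local group. Hence $iX$ belongs to the Lie algebra $\mathfrak{su}(n,1)$ of $\operatorname{Aut}(\mathbb S)$. It follows that $X$ extends to projective space, and by analytic continuation $T^\sigma$ is its flow for all $\sigma\in\mathbb H$.

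Next we determine $X$. Given $s>0$, identify $\mathbb S$ with $\mathbb B^n$ so that $T^s(\mathbf e)$ becomes the origin. Since $iX\in\mathfrak{su}(n,1)$, in these coordinates
$$
X(z)=b_s-A_sz+\langle z,b_s\rangle z
$$
with $b_s\in\mathbb C^n$ and $A_s$ Hermitian. The forward flow preserves the ball, so $\re\langle X(z),z\rangle\leq0$ on the sphere. That is,
$$
2\re\langle z,b_s\rangle\leq\langle A_sz,z\rangle\qquad\text{for }|z|=1.
$$
Thus $A_s\geq0$ and $2|b_s|\leq\|A_s\|\leq\tr A_s$. The invariant volume density is stationary at the origin, so
$$
\frac{d}{ds}\log\operatorname{Jac}T^s(\mathbf e)=-2\tr A_s.
$$
Exponential decay is excluded by \eqref{poly}, and therefore $\inf_s\tr A_s=0$. So $iX$ has arbitrarily small conjugates in $\mathfrak{su}(n,1)$, which implies that it is nilpotent.

A nilpotent element of $\mathfrak{su}(n,1)$ is conjugate to a generator of Heisenberg translations of $\mathbb S$ (see \cite{Go}). So for some $\Theta\in\operatorname{Aut}(\mathbb S)$ we have
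$$
\Theta^*(iX)=(i\mu+2\langle x',a\rangle,\,a),\qquad\mu\in\mathbb R,\ a\in\mathbb C^{n-1}.
$$
The derivative of $\eta$ along the real flow of $\Theta^*X$ is $\mu+4\im\langle x',a\rangle$, and this must be nonnegative on $b\mathbb S$. Hence $a=0$ and $\Theta^*X=(\mu,0)$ with $\mu\geq0$. Heisenberg translations and dilations act transitively on $\mathbb S$ and only rescale $\mu$. So we may assume that $\Theta(\mathbf e)=\mathbf e$.

Finally, a subsequence of $g_j(q_j+t_jy)$ converges on the half space to a map into $\mathbb S$. By Liouville's theorem the limit depends only on $\zeta=\langle y,\nu\rangle$. It equals $\Theta(1+\mu(\zeta-1),0)$ for $\re\zeta>1$, and hence for all $\zeta\in\mathbb H$. This forces $\mu\leq1$. If $\mu<1$, the integral curve of $X$ through $\mathbf e$ stays in $\mathbb S$ for all times in $[-1,0]$. Then for large $j$ the integral curve of $X_j$ stays in $g_j(\Omega)$ for these times. Applying $E_j$ at time $-1$ we get $q_j\in\Omega$, which is false. So $\mu=1$.
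\end{proof}

We set
$$
\varepsilon(t)=\sup\left\{\frac{\delta(w)|f'(w)|}{u(w)^{1/2}}:\ w\in\Omega,\ \delta(w)\leq t\right\}.
$$
This function is nondecreasing, and it is bounded by \eqref{basic}.

\begin{lemma}\label{first}
As $t\to0$ we have, uniformly in $q$,
$$
\frac{u(q(2t))}{u(q(t))}\to2,\qquad\frac{J(q(2t))}{J(q(t))}\to1,\qquad\varepsilon(t)\to0.
$$
\end{lemma}

\begin{proof}
It suffices to prove the limits along a subsequence of any given rescaling. Let $\Theta$ be as in Lemma \ref{flow}. Since $\Theta$ is fractional linear, there is an affine function $\ell$ without zeros on $\mathbb S$ such that $\eta\circ\Theta=\eta/|\ell|^2$ and $\det\Theta'$ is a constant multiple of $\ell^{-n-1}$. Write $\ell(\zeta,0)=a\zeta+b$. Lemma \ref{setup}(ii) gives
\begin{equation}\label{limit}
\frac{u(q_j+t_jy)}{u(w_j)}\to U(\langle y,\nu\rangle),\qquad U(\zeta)=\frac{\re\zeta}{|a\zeta+b|^2}.
\end{equation}

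We show that $a=0$. Note that
$$
\frac1{U(1/2)}+\frac1{U(2)}-\frac2{U(1)}=\frac{|a|^2+|b|^2}2>0.
$$
The rescaling was arbitrary, so there is $t_1>0$ such that
$$
\frac1{u(q(t/2))}+\frac1{u(q(2t))}>\frac2{u(q(t))}\qquad\text{for all }q\text{ and all }t\leq t_1.
$$
If $u(q(2t))\leq u(q(t))$, it follows that $u(q(2^kt))$ decreases with $k$ until $2^kt\in(t_1,2t_1]$. Then $u(q(t))$ is bounded below by a fixed positive constant, which is impossible for small $t$. Hence $U(2s)\geq U(s)$ for all $s>0$, and letting $s\to\infty$ we get $a=0$.

Now $\ell$ depends only on $x'$. It has no zeros on $\mathbb S$, so it is constant. Thus $U(\zeta)=\re\zeta$, which gives the first limit. Moreover
$$
\frac{\det g_j'(q_j(2t_j))}{\det g_j'(w_j)}=\det(T_j^1)'(\mathbf e)\to1,
$$
and the second limit follows from Lemma \ref{setup}(iii).

Since the limit in \eqref{limit} is harmonic, the Laplacians of the left hand sides tend to zero as distributions. By strict plurisubharmonicity of $\rho$, these Laplacians are at most $-c\,t_j^2|f'(q_j+t_jy)|^2/u(w_j)$. The submean inequality now gives $t_j^2|f'(w_j)|^2/u(w_j)\to0$, which is the third limit.
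\end{proof}

We record some consequences. By the first limit and \eqref{basic}, for each $\gamma>0$ there is $C_\gamma$ such that
\begin{equation}\label{power}
C_\gamma^{-1}(r/t)^{1-\gamma}\leq\frac{u(q(r))}{u(q(t))}\leq C_\gamma(r/t)^{1+\gamma},\qquad0<t\leq r\leq t_0.
\end{equation}
In particular $c\delta^2\leq u\leq C\delta^{1/2}$, and so $|f'|\leq C\delta^{-3/4}$. By the Hardy--Littlewood lemma, $f$ extends to a H\"older continuous map on $\overline\Omega$.

Let $\mathbb B(q,r)$ be the Euclidean ball, where $r\leq t_0$. Let $w\in\Omega\cap\mathbb B(q,r)$, and write $w=q'(\delta(w))$. The segment from $q(r)$ to $q'(r)$ has length at most $4r$, and $r/2\leq\delta\leq3r$ on it if $t_0$ is small. So $u\asymp u(q(r))$ on this segment. Applying \eqref{power} at $q'$ we get
\begin{equation}\label{decay}
u(w)\leq C\,u(q(r))\,(\delta(w)/r)^\theta,\qquad w\in\Omega\cap\mathbb B(q,r),
\end{equation}
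with $\theta=1/2$. Integrating $f'$ along the polygon through $q,q(r),q'(r),w$, and using \eqref{power} on the two normal segments, we also get
\begin{equation}\label{osc}
|f(w)-f(q)|\leq C\varepsilon(3r)\,u(q(r))^{1/2},\qquad w\in\Omega\cap\mathbb B(q,r).
\end{equation}

\subsection{Estimate (d)}

In this subsection $b\Omega$ is of class $\mathcal C^{1,\alpha}$. Set $x_q(w)=\re\langle w-q,\nu_q\rangle$ and $s_r=C_0r^{1+\alpha}$. We choose $C_0$ large and $t_0$ small so that, for $r\leq2t_0$, we have $s_r\leq r/100$ and $|x_q|<s_r$ on $b\Omega\cap\mathbb B(q,r)$.

The first lemma is a standard argument from Schauder theory. It will control the normal component of $\nabla^3f$.

\begin{lemma}\label{harmonic}
Let $h$ be harmonic on $\Omega$ and let $q\in b\Omega$. Suppose that for each $r\leq t_0$ there is a number $m(r)$ such that
$$
|h|\leq r^{-\alpha}m(r)\ \text{ on }\Omega\cap\mathbb B(q,r),\qquad|h|\leq m(r)\ \text{ on }\Omega\cap\mathbb B(q,r)\cap\{x_q\leq s_r\}.
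$$
Then for $t\leq t_0/16$ we have
$$
|\nabla^3h(q(t))|\leq C\sum_r r^{-3}m(r),
$$
where $r$ runs over the numbers $2^kt$ in $[16t,t_0]$.
\end{lemma}

\begin{proof}
The function $\tilde h=h(\cdot+s_r\nu_q)$ is harmonic near the closure of the half ball $\mathbb B(q,r/2)\cap\{x_q>0\}$. Extend its values on the hemisphere to an odd function of $x_q$ on the sphere, and let $h_r$ be the Poisson integral. Then $h_r$ is odd in $x_q$ and bounded by $r^{-\alpha}m(r)$. So $|\nabla h_r|\leq Cm(r)/s_r$ on $\mathbb B(q,r/3)$. By the maximum principle for bounded harmonic functions, $|h_r-\tilde h|\leq m(r)$ on the half ball. Therefore
\begin{equation}\label{approx}
|h-h_r|\leq Cm(r)\quad\text{on }\mathbb B(q,r/4)\cap\{x_q\geq s_r\}.
\end{equation}

It follows that $|h_r-h_{2r}|\leq C(m(r)+m(2r))$ on all of $\mathbb B(q,r/4)$. Indeed, we use \eqref{approx} where $x_q\geq s_{2r}$, the gradient bounds where $|x_q|\leq s_{2r}$, and oddness elsewhere. Hence
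$$
|\nabla^3(h_r-h_{2r})(q(t))|\leq Cr^{-3}(m(r)+m(2r)),\qquad 16t\leq r\leq t_0/2.
$$
For $r=16t$ the set in \eqref{approx} contains $\mathbb B(q(t),t/2)$, so $|\nabla^3(h-h_r)(q(t))|\leq Cr^{-3}m(r)$. For the largest $r$ in the sum we have $r>t_0/2$, so $|\nabla^3h_r(q(t))|\leq Cm(r)$. Adding these estimates proves the lemma.
\end{proof}

The second lemma recovers a holomorphic vector from its normal component. For $z$ near $bD$ let
$$
\Sigma_z=\{z+\xi:\ \partial\rho(z)\cdot\xi=0,\ |\xi|\leq c_0\delta_D(z)^{1/2}\}.
$$
We take $c_0$ so small that the corresponding ball of twice the radius lies in $D$. Then $\Sigma_z$ lies within Kobayashi distance $1$ of $z$.

\begin{lemma}\label{levi}
If $Y$ is a holomorphic map from a neighborhood of $\Sigma_z$ to $\mathbb C^n$, then
$$
|Y(z)|\leq C\delta_D(z)^{-1/2}\sup_{\Sigma_z}|\partial\rho\cdot Y|+o(1)\sup_{\Sigma_z}|Y|,
$$
where $o(1)$ does not depend on $Y$ and tends to zero as $z\to bD$.
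\end{lemma}

\begin{proof}
Let $r=c_0\delta_D(z)^{1/2}$, and let $\xi$ be a unit vector with $\partial\rho(z)\cdot\xi=0$. Since $\rho$ is of class $\mathcal C^2$, for $|\lambda|=r$ we have
$$
\rho_j(z+\lambda\xi)=\rho_j(z)+\lambda\sum_k\rho_{jk}(z)\xi_k+\bar\lambda\sum_k\rho_{j\bar k}(z)\bar\xi_k+o(r).
$$
Multiply by $\lambda Y_j(z+\lambda\xi)$, sum over $j$, and average over the circle. The first two terms on the right contribute nothing, so
$$
r^2\Big|\sum_{j,k}\rho_{j\bar k}(z)Y_j(z)\bar\xi_k\Big|\leq r\sup_{\Sigma_z}|\partial\rho\cdot Y|+o(r^2)\sup_{\Sigma_z}|Y|.
$$
The component of $Y(z)$ orthogonal to $\ker\partial\rho(z)$ is $O(|\partial\rho(z)\cdot Y(z)|)$. Take $\xi$ in the direction of the other component, and use that $\rho$ is strictly plurisubharmonic.
\end{proof}

For $q\in b\Omega$ we define the pluriharmonic function
$$
H_q=-2\re\big(\partial\rho(f(q))\cdot(f-f(q))\big).
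$$
Taylor's formula for $\rho$ and \eqref{osc} give
\begin{equation}\label{taylor}
|H_q-u|\leq C\varepsilon(3r)^2u(q(r))\quad\text{on }\Omega\cap\mathbb B(q,r).
\end{equation}
The error is quadratic in $\varepsilon$, and this is the source of the gain in regularity.

\begin{lemma}\label{gain}
Suppose that \eqref{decay} holds for some $\theta\in(0,1]$. Let $\omega(t)=t^\beta+\tau$ with $0<\beta\leq1$ and $\tau\geq0$, and suppose that for some $M\geq1$,
$$
\varepsilon(t)^2+t^{\theta\alpha}\leq M\omega(t),\qquad0<t\leq1.
$$
Then, with $C$ independent of $M$ and $\tau$,
\begin{itemize}
\item[(i)] $t^3|\nabla^3H_q(q(t))|\leq CM\omega(t)u(q(t))$ for $t\leq t_0/16$,
\item[(ii)] $\delta^3|\nabla^3f|\leq CM\omega(\delta)u^{1/2}$ on $\Omega$,
\item[(iii)] if $\beta<1/2$, then $\varepsilon\leq CM\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\tau>0$, since the case $\tau=0$ follows in the limit. Note that $\omega(r)\leq(r/t)^\beta\omega(t)$ for $r\geq t$.

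On $\Omega\cap\mathbb B(q,r)$ we have $|H_q|\leq Cu(q(r))$, by \eqref{decay} and \eqref{taylor}. Where in addition $x_q\leq s_r$, we have $\delta\leq Cr^{1+\alpha}$, and so
$$
|H_q|\leq C\big(r^{\theta\alpha}+\varepsilon(3r)^2\big)u(q(r)).
$$
Thus Lemma \ref{harmonic} applies with $m(r)=CM\omega(r)u(q(r))$. By \eqref{power} we have $m(r)\leq C(r/t)^{5/2}m(t)$ for $r\geq t$, and summation gives (i).

Let $N$ be the supremum of $\delta^3|\nabla^3f|/(\omega(\delta)u^{1/2})$ over $\Omega$. It is finite by \eqref{basic} and the Cauchy estimates, since $\tau>0$. Let $Z$ be a third order partial derivative of $f$. At a point $w=q(t)$ with $t=\delta(w)$ small, (i) and \eqref{osc} give
\begin{align*}
|\partial\rho(f(w))\cdot Z(w)|&\leq C|\nabla^3H_q(w)|+C|f(w)-f(q)|\,|Z(w)|\\
&\leq C\big(M+\varepsilon(6t)N\big)\,\omega(t)u(w)t^{-3}.
\end{align*}
We apply Lemma \ref{levi} to $Y=Z\circ f^{-1}$. By \eqref{basic} and Lemma \ref{harnack}, each of $u$, $\delta$ and $\omega(\delta)$ varies by a bounded factor on $B(w,1)$. Since $\varepsilon(t)\to0$, we get
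$$
\delta(w)^3|\nabla^3f(w)|\leq\big(CM+o(1)N\big)\,\omega(\delta(w))\,u(w)^{1/2}
$$
as $w\to b\Omega$, where $o(1)$ is independent of $M$ and $\tau$. So outside a fixed compact set the quotient defining $N$ is at most $CM+N/2$. On that compact set it is at most $C$. Hence $N\leq CM$, which is (ii).

Let $\beta<1/2$, and choose $\gamma>0$ with $\beta+(1+\gamma)/2<1$. Integrating twice along the normal, and using (ii) and \eqref{power}, we find
$$
|f'(q(t))|\leq C+CM\int_t^{t_0}\frac{\omega(r)u(q(r))^{1/2}}{r^2}\,dr\leq C+CM\,\frac{\omega(t)u(q(t))^{1/2}}t.
$$
By \eqref{power} we also have $t\leq Ct^\beta u(q(t))^{1/2}$, so (iii) follows.
\end{proof}

We can now put the estimates together.

\begin{proof}[Proof of Theorem \ref{regularity}]
We saw after \eqref{power} that $f$ is H\"older continuous and that $\delta^2\leq Cu$. Lemma \ref{shrink} and the Cauchy estimates therefore give $|(f^{-1})'|\leq C\delta_D^{\beta_0/2-1}$. So $f^{-1}$ is H\"older continuous too, and the two extensions are inverse to each other. This proves (i).

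Now let $b\Omega$ be of class $\mathcal C^{1,\alpha}$. We first obtain a rate for $\varepsilon$. Take $\theta=1/2$, $\beta=\alpha/4$ and $\tau>0$, and let $N_\tau=\sup\varepsilon/\omega<\infty$. Let $\kappa>0$. By Lemma \ref{first} we have $\varepsilon(t)\leq\kappa$ for small $t$. So the hypothesis of Lemma \ref{gain} holds with $M=\kappa N_\tau+C_\kappa$, where $C_\kappa$ is independent of $\tau$. Part (iii) of that lemma gives
$$
N_\tau\leq C(\kappa N_\tau+C_\kappa).
$$
Choosing $\kappa=1/(2C)$ and letting $\tau\to0$, we get
\begin{equation}\label{rate}
\varepsilon(t)\leq Ct^{\alpha/4}.
\end{equation}
From now on $\tau=0$.

Next we show that $u\asymp\delta$. Keep $\beta=\alpha/4$, and set $\psi(t)=H_q(q(t))$. By \eqref{taylor} we have $\psi(t)/u(q(t))\to1$ uniformly in $q$. By Lemma \ref{gain}(i) and \eqref{power} we have $|\psi'''(t)|\leq Ct^{\beta/2-2}$. Since $\psi(0)=0$, integration gives
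$$
\psi(t)=\lambda_qt+O(t^{1+\beta/2}),\qquad|\lambda_q|\leq C,
$$
uniformly in $q$. On the other hand $\psi(t)\geq ct^{1+\beta/4}$ for small $t$, by \eqref{power}. Comparing the two at one fixed small $t$, we see that $\lambda_q\geq c$. So $u\asymp\delta$, and \eqref{decay} holds with $\theta=1$.

Suppose that $\alpha<1$. By \eqref{rate} we may apply Lemma \ref{gain}(iii) with $\beta=\alpha/2$, and we get $\varepsilon(t)\leq Ct^{\alpha/2}$. Then Lemma \ref{gain}(ii) with $\theta=1$ and $\beta=\alpha$ gives
$$
|\nabla^3f|\leq C\delta^{\alpha-5/2}.
$$
If $\alpha=1$, we first use this estimate with the exponent $3/4$ to see that $f'$ is bounded. Hence $\varepsilon(t)\leq Ct^{1/2}$, and Lemma \ref{gain}(ii) applies with $\theta=\beta=1$. The Hardy--Littlewood lemma now gives $f\in\mathcal C^{\alpha+1/2}(\overline\Omega)$ for $\alpha\neq1/2$. This proves (ii).

Finally let $\alpha>1/2$. Then $J\in\mathcal C^{\alpha-1/2}(\overline\Omega)$. If $J(q)=0$ for some $q\in b\Omega$, then $J(q(2^{-k}))$ decays exponentially in $k$. This contradicts the second limit in Lemma \ref{first}. So $f'$ is invertible on $\overline\Omega$. The formula $(f^{-1})'=(f')^{-1}\circ f^{-1}$ shows first that $f^{-1}$ is Lipschitz, and then that $(f^{-1})'\in\mathcal C^{\alpha-1/2}(\overline D)$. This proves (iii).
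\end{proof}

\begin{remark}
If $\Omega$ is also strictly pseudoconvex of class $\mathcal C^2$, the proof shows that every proper holomorphic map $f:\Omega\to D$ is of class $\mathcal C^{3/2}(\overline\Omega)$, with $\det f'\neq0$ on $\overline\Omega$. Indeed, $f$ is an unbranched covering \cite{Pi}, so it preserves the infinitesimal Kobayashi metric. Lemmas \ref{harnack} and \ref{shrink} concern only $\Omega$, and they hold by the case of the identity map. In the remaining estimates for $f$, the inverse is needed only on the images of balls under $\Lambda_j^{-1}$ and on neighborhoods of the balls $\Sigma_z$. On these sets we may use a single-valued branch.
\end{remark}

\section{An example}\label{example}

We show that the loss of half a derivative, known from \cite{Kh} for smoother boundaries, cannot be avoided. Let $0<\alpha\leq1$ and $\phi(\zeta)=(1-\zeta)^{\alpha+1/2+i}$. For small $\epsilon>0$ let $\Omega$ be the image of $\mathbb B^n$ under the shear $z\mapsto(z_1,z_2+\epsilon\phi(z_1),z_3,\dots,z_n)$, and let $f:\Omega\to\mathbb B^n$ be the inverse map.

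Put $s=|1-w_1|$. On $\overline\Omega$ we have $\re(1-w_1)\geq0$ and $|w_2|^2\leq4s$. Let
$$
\chi(w)=\chi_1(\arg(1-w_1))\,\chi_2(|w_2|^2/s),
$$
where $\chi_1\in\mathcal C_c^\infty(-\pi,\pi)$ equals $1$ on $[-\pi/2,\pi/2]$, and $\chi_2\in\mathcal C_c^\infty(\mathbb R)$ equals $1$ on $[0,4]$. On $2\mathbb B^n$ we define
$$
G(w)=\chi(w)\big(\epsilon|\phi(w_1)|^2-2\re(\bar w_2\phi(w_1))\big),
$$
with $G=0$ where $w_1=1$. Since $|w_2|\leq Cs^{1/2}$ on the support of $\chi$, we have
$$
|\nabla^kG|\leq Cs^{1+\alpha-k},\qquad k=0,1,2.
$$
Hence $G$ is bounded in $\mathcal C^{1,\alpha}$. For small $\epsilon$ the set $\{w\in2\mathbb B^n:|w|^2-1+\epsilon G<0\}$ is therefore connected and of class $\mathcal C^{1,\alpha}$. Its defining function equals $|f|^2-1$ on $\overline\Omega$. So it contains $\Omega$ and does not meet $b\Omega$, which means that it equals $\Omega$.

Along the normal at $(1,0,\dots,0)$ we have
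$$
f_2(1-t,0,\dots,0)=-\epsilon\,t^{\alpha+1/2+i}.
$$
Thus $f$ is not of class $\mathcal C^\gamma(\overline\Omega)$ for any $\gamma>\alpha+1/2$, and it is not of class $\mathcal C^1(\overline\Omega)$ if $\alpha\leq1/2$.

Now take instead $\phi(\zeta)=(1-\zeta)^{3/2}/\log\frac{10}{1-\zeta}$. Then the estimates hold with $\alpha=1$, and in addition $\nabla^2G\to0$ as $s\to0$. So $G$ is of class $\mathcal C^2$, and for small $\epsilon$ the domain $\Omega$ is strictly convex of class $\mathcal C^2$. The map $f$ is not of class $\mathcal C^\gamma(\overline\Omega)$ for any $\gamma>3/2$.

\begin{thebibliography}{99}

\bibitem{BB} Z. M. Balogh and M. Bonk, \emph{Gromov hyperbolicity and the Kobayashi metric on strictly pseudoconvex domains}, Comment. Math. Helv. \textbf{75} (2000), 504--533.

\bibitem{BP} E. Bedford and S. Pinchuk, \emph{Domains in $\mathbb C^2$ with noncompact groups of holomorphic automorphisms}, Mat. Sb. \textbf{135} (1988), 147--157.

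\bibitem{Be} S. Bell, \emph{Biholomorphic mappings and the $\bar\partial$-problem}, Ann. of Math. \textbf{114} (1981), 103--113.

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{DGZ} F. Deng, Q. Guan and L. Zhang, \emph{Properties of squeezing functions and global transformations of bounded domains}, Trans. Amer. Math. Soc. \textbf{368} (2016), 2679--2696.

\bibitem{DFW} K. Diederich, J. E. Forn\ae ss and E. F. Wold, \emph{Exposing points on the boundary of a strictly pseudoconvex or a locally convexifiable domain of finite 1-type}, J. Geom. Anal. \textbf{24} (2014), 2124--2134.

\bibitem{Fe} C. Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. \textbf{26} (1974), 1--65.

\bibitem{FW1} J. E. Forn\ae ss and E. F. Wold, \emph{An estimate for the squeezing function and estimates of invariant metrics}, Complex Analysis and Geometry, Springer Proc. Math. Stat. \textbf{144} (2015), 135--147.

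\bibitem{FW2} J. E. Forn\ae ss and E. F. Wold, \emph{A non-strictly pseudoconvex domain for which the squeezing function tends to one towards the boundary}, Pacific J. Math. \textbf{297} (2018), 79--86; arXiv:1611.04464.

\bibitem{Go} W. M. Goldman, \emph{Complex hyperbolic geometry}, Oxford University Press, 1999.

\bibitem{He} G. M. Henkin, \emph{An analytic polyhedron is not holomorphically equivalent to a strictly pseudoconvex domain}, Dokl. Akad. Nauk SSSR \textbf{210} (1973), 1026--1029.

\bibitem{JK} S. Joo and K.-T. Kim, \emph{On boundary points at which the squeezing function tends to one}, arXiv:1611.08356.

\bibitem{Kh} Yu. V. Khurumov, \emph{Boundary smoothness of proper holomorphic mappings of strictly pseudoconvex domains}, Mat. Zametki \textbf{48} (1990), 149--150.

\bibitem{Pi} S. Pinchuk, \emph{Holomorphic inequivalence of some classes of domains in $\mathbb C^n$}, Mat. Sb. \textbf{111} (1980), 67--94.

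\bibitem{PK} S. Pinchuk and S. Khasanov, \emph{Asymptotically holomorphic functions and their applications}, Mat. Sb. \textbf{134} (1987), 546--555.

\bibitem{Q} X. Qin, \emph{Normal limits of the squeezing function and strict pseudoconvexity}, arXiv:2611.16703.

\bibitem{Su} A. Sukhov, \emph{On holomorphic mappings of strictly pseudoconvex domains}, Sb. Math. \textbf{213} (2022).

\bibitem{Z1} A. Zimmer, \emph{Characterizing strong pseudoconvexity, obstructions to biholomorphisms, and Lyapunov exponents}, Math. Ann. \textbf{374} (2019), 1811--1844; arXiv:1703.01511.

\bibitem{Z2} A. Zimmer, \emph{Smoothly bounded domains covering compact manifolds}, arXiv:1910.05288.

\end{thebibliography}

\end{document}
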